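\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\bf Sparsity of non-injective specializations\\ over bases of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $A$ be an abelian scheme over a variety $X$ defined over a number field, and let $\Gamma$ be a finitely generated group of sections. Assume that no nonconstant section in $\Gamma$ becomes constant along a covering family of subvarieties of positive dimension. We prove that for every $\eps>0$, outside a proper closed subset of $X$, the specialization homomorphism is injective at all but $O(T^\eps)$ points of bounded degree and height at most $T$. There is no restriction on the dimensions of $X$ and $A$. The proof rests on an open image theorem, with uniformly bounded index, that holds for every $\ell$-adic local system. We illustrate the result on a family of hyperelliptic Jacobians with $2g$ parameters.
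\end{abstract}

\footnotetext{{\it 2020 Mathematics Subject Classification.} 11G10, 14G05, 11F80.\\
{\it Key words and phrases.} abelian scheme, specialization homomorphism, $\ell$-adic local system, determinant method}

\section{Introduction}\label{s1}

Let $K\subset\C$ be a number field, let $X\subset\PP^N_K$ be a smooth, geometrically irreducible, locally closed subvariety of dimension $n\geq1$, and let
$$A\longrightarrow X$$
be an abelian scheme. Fix a finitely generated subgroup $\Gamma\subset A(X)$. Each point $x\in X(\bar K)$ gives a specialization homomorphism
$$\sigma_x:\Gamma\longrightarrow A_x(K(x)),\qquad P\longmapsto P(x).$$
We call $x$ \emph{exceptional} if $\sigma_x$ is not injective. Let $H$ be the absolute multiplicative Weil height, and put
$$X(\delta,T)=\{x\in X(\bar K):\ [K(x):K]\leq\delta,\ H(x)\leq T\}.$$

In 1952 A. N\'eron \cite{Ne} proved that the exceptional rational points form a thin set. If $K=\Q$ and $X$ is open in $\PP^n$, this bounds the number of those of height at most $T$ by $O(T^{n+1/2}\log T)$, out of about $T^{n+1}$ points (see \cite[Chapters 11 and 13]{Se}). In 1983 J. H. Silverman \cite{Si} proved that if $X$ is a curve and $A$ has no constant part, then the exceptional points have bounded height.

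Much less is known for $n\geq2$. In 1989 D. Masser \cite{Ma} showed that the exceptional points in $X(\delta,T)$ lie on a hypersurface section of degree $O((\log T)^\kappa)$, for some $\kappa$. For rational points of $\PP^n_\Q$ this gives the bound $O(T^n(\log T)^\kappa)$. More recently T. Ge \cite{Ge} extended Silverman's theorem to families of maximal variation whose simple factors have dimension at least $n$ (see also \cite{BCGT}). As far as we know, Masser's bound is still the best one for general families.

In this paper we lower the exponent from $n$ to any $\eps>0$, after removing a proper closed subset. Some hypothesis is needed for this, and we now introduce it. By a \emph{subvariety} we mean an irreducible closed subvariety of $X_\C$. Its degree is the degree of its closure in $\PP^N$. A section $P$ is \emph{constant on} a subvariety $V$ if
\begin{equation}\label{const}
mP=\tau(b)\quad\text{in }A(L)
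\end{equation}
for some integer $m\geq1$, finite extension $L$ of $\C(V)$, complex abelian variety $B$, homomorphism $\tau:B_L\to A_L$ and point $b\in B(\C)$. We call $V$ \emph{degenerate} if some $P\in\Gamma$ is constant on $V$ but not on $X$. The main results are the following.

\begin{theorem}\label{main}
Assume that $\Gamma$ satisfies the following condition.

{\rm (N)} The degenerate subvarieties of positive dimension do not cover a nonempty Zariski open subset of $X_\C$.

\noindent Then for every $\delta\geq1$ and $\eps>0$ there are a proper closed subset $Z\subset X$ and a constant $c$ such that, for all $T\geq1$,
$$\#\{x\in X(\delta,T)\setminus Z:\ \sigma_x\text{ is not injective}\}\leq cT^\eps.$$
\end{theorem}

Condition (N) always holds if $n=1$. It also holds if the generic fibre is geometrically simple and the moduli map is generically finite (Lemma \ref{simple}). Without (N) the conclusion can fail, and under (N) the bound $cT^\eps$ cannot be replaced by a constant (Remark \ref{sharp}). The next theorem needs no hypothesis.

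\begin{theorem}\label{cover}
For every $\delta\geq1$ and $\eps>0$ there is a constant $c$ with the following property. For every $T\geq1$ there is a set of at most $cT^\eps$ subvarieties of degree at most $c$ such that each $x\in X(\delta,T)$ lies on a member $V$ of this set with
$$\ker\sigma_x=\{P\in\Gamma:\ P\text{ vanishes identically on }V\}.$$
\end{theorem}

Both theorems follow from a statement on Galois images. Let $\ell$ be a prime and let $\cL$ be a lisse sheaf of free $\Z_\ell$-modules of rank $r\geq1$ on $X$. For $x\in X(\bar K)$ let $\Pi_x\subset\GL(\cL_x)$ be the image of $\mathrm{Gal}(\bar K/K(x))$. For a subvariety $V$ let $V^\circ$ be its smooth locus. Let $M_V\subset\GL(\cL_x)$ be the image of the geometric \'etale fundamental group of $V^\circ$ with base point $x\in V^\circ$. We say that $x$ is \emph{$c$-generic on $V$} if
$$x\in V^\circ\quad\text{and}\quad[M_V:M_V\cap\Pi_x]\leq c.$$

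\begin{theorem}\label{adic}
For every $\cL$, $\delta\geq1$ and $\eps>0$ there is a constant $c$ with the following property. For every $T\geq1$ there is a set of at most $cT^\eps$ subvarieties of degree at most $c$ such that each $x\in X(\delta,T)$ is $c$-generic on one of them.
\end{theorem}

Here $\cL$ need not be semisimple, of geometric origin, or unramified almost everywhere.

\begin{theorem}\label{open}
Assume that the Lie algebra of $M_X$ is simple, and that the subvarieties $V$ of positive dimension with finite $M_V$ do not cover a nonempty Zariski open subset of $X_\C$. Then for every $\delta\geq1$ and $\eps>0$ there are a proper closed subset $Z\subset X$ and a constant $c$ such that, for every $T\geq1$, all but at most $cT^\eps$ points of $X(\delta,T)\setminus Z$ are $c$-generic on $X$.
\end{theorem}

For curves A. Cadoret and A. Tamagawa \cite{CT} proved this with finitely many exceptions. In higher dimension the rational points with non-open image are conjectured not to be Zariski dense (see \cite{Ca}). We do not prove that conjecture, nor its analogue for exceptional points of families without constant part. Our results are counting statements, and $Z$ depends on $\eps$.

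We use the determinant method of Bombieri and Pila \cite{BP} and Heath-Brown \cite{HB}, in the form given by Broberg \cite{Br}. The idea of applying it on \'etale covers of large degree, and then repeating it on the resulting subvarieties, is due to Ellenberg, Lawrence and Venkatesh \cite{ELV}. It was developed further in \cite{BM} and \cite{Ch}. Those papers count $S$-integral points, which lift to finitely many twists of any given cover. Rational points do not have this property. However, a rational point with small Galois image does lift to one of boundedly many covers. This observation underlies N\'eron's proof, Serre's Frattini argument \cite[Section 10.6]{Se} and \cite{CT}.

The difficulty in combining the two ideas is that the covers change with the subvariety, and we have no control over their equations. We overcome it in Lemma \ref{key}, by embedding all of them in one fixed cover of $X\times X$.

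Theorems \ref{adic} and \ref{open} are proved in Section \ref{s2}, and Theorems \ref{main} and \ref{cover} in Section \ref{s3}. In Section \ref{s4} we verify condition (N) for a family of Jacobians of dimension $g$ over a base of dimension $2g$.

\section{Specialization of $\ell$-adic local systems}\label{s2}

In this section we prove Theorems \ref{adic} and \ref{open}. We treat $K$-rational points first and pass to points of bounded degree at the end.

The degree of a locally closed set is the sum of the degrees of its geometric irreducible components. By B\'ezout's theorem, intersections, closures of projections and singular loci of sets of bounded degree have bounded degree. We also use the following standard facts.

\begin{itemize}
\item[(a)] The $K$-points of a closed $K$-subset $Z\subset X$ of bounded degree lie on boundedly many subvarieties of $Z$ that are defined over $K$ and have bounded degree \cite[Lemma 2.4]{ELV}.

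\item[(b)] Let $Y\to Y'$ be a dominant morphism of smooth irreducible complex varieties. Then the index of the image of $\pi_1(Y)$ in $\pi_1(Y')$ is at most the number of irreducible components of a general fibre.

\item[(c)] Let $\phi:Y\to Y'$ be a quasi-finite morphism between locally closed $K$-subsets of projective spaces. Then there is $C$ with $H(y)\leq C\,H(\phi(y))^C$ for all $y\in Y(\bar K)$. Indeed, on a dense open subset of each component, every ratio of coordinates of $y$ is a root of a nonzero polynomial whose coefficients are fixed forms in $\phi(y)$. Now use Noetherian induction.
\end{itemize}

The arithmetic input is the following theorem of Broberg (\cite{Br}; see \cite[Theorem 2.6]{ELV}), which we state with a weaker exponent.

\begin{theorem}\label{broberg}
Let $Y\subset\PP^M_K$ be closed and geometrically irreducible, of dimension $m\geq1$ and degree $\Delta$. For $B\geq1$, the points of $Y(K)$ of height at most $B$ lie on
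$$O\big(B^{[K:\Q](m+2)/\Delta^{1/m}}\big)$$
hypersurfaces over $K$ of degree $O(1)$, none of which contains $Y$. The implied constants depend only on $K$, $M$ and $\Delta$.
\end{theorem}

The next lemma is well known. Part (i) is also used in \cite{BM}.

\begin{lemma}\label{classes}
For each $D$, the subvarieties of degree at most $D$ can be divided into finitely many classes with the following properties.

{\rm (i)} The members $V$ of a class have the same dimension, and the images of their topological fundamental groups $\pi_1(V^\circ)$ are conjugate in $\pi_1(X(\C))$.

{\rm (ii)} If the union of the members of a class is Zariski dense, then it contains a nonempty Zariski open set, and the normalizer of the image of $\pi_1(V^\circ)$ has finite index in $\pi_1(X(\C))$.
\end{lemma}

We call the classes in (ii) \emph{dense}.

\begin{proof}
The closures of these subvarieties have finitely many Hilbert polynomials \cite[Lemma 2.4]{ELV}. So they are the fibres of a flat family over a scheme $S$ of finite type. The varieties $V^\circ$ are then the fibres of a smooth morphism $\mathcal W\to S$, with $\mathcal W\subset X_\C\times S$.

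By \cite[Corollaire 5.1]{Ve} we can divide $S$ into finitely many smooth irreducible strata, over each of which $\mathcal W$ is a locally trivial topological fibration. The strata define the classes. Transport along a path in a stratum gives (i).

Over a stratum the total space is smooth and irreducible, and the image of $\pi_1(V^\circ)$ is normal in its fundamental group. For a dense class this total space dominates $X$. Now (ii) follows from Chevalley's theorem and (b).
\end{proof}

For a closed subgroup $G\subset\GL_r(\Z_\ell)$, let $G(i)$ be the kernel of reduction modulo $\ell^i$ on $G$.

\begin{lemma}\label{group}
Let $G\subset\GL_r(\Z_\ell)$ be a closed subgroup and let $d\geq1$.

{\rm (i)} The number of open subgroups of $G$ of index at most $d$ is bounded in terms of $d$, $r$ and $\ell$.

{\rm (ii)} Every closed subgroup $\Pi\subset G$ with $[G:\Pi]>d$ is contained in an open subgroup $U$ with $d<[G:U]\leq d\ell^{r^2}$.
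\end{lemma}

\begin{proof}
(i) The group $\GL_r(\Z_\ell)$ has finite rank \cite[Chapters 3 and 5]{DDMS}. This means that each closed subgroup is topologically generated by a number of elements bounded in terms of $r$ and $\ell$. Hence $G$ has boundedly many continuous actions on a set with at most $d$ elements.

(ii) The subgroups $\Pi G(i)$ decrease from $G$, and their intersection is $\Pi$. Each has index at most $\ell^{r^2}$ in the preceding one. Take the first whose index in $G$ exceeds $d$.
\end{proof}

The following lemma is the main step.

\begin{lemma}\label{key}
For every $D$ and $\eta>0$ there is a constant $c$ with the following property. Let $V$ be a subvariety defined over $K$, of dimension $m\geq1$ and degree at most $D$, and let $T\geq1$. Then the points of $V^\circ(K)$ of height at most $T$ that are not $c$-generic on $V$ lie on at most $cT^\eta$ closed $K$-subsets of $V$, each of dimension less than $m$ and degree at most $c$.
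\end{lemma}

\begin{proof}
Choose an integer $d$ with
\begin{equation}\label{choice}
2[K:\Q](n+2)\,d^{-1/n}\leq\eta .
\end{equation}
In this proof ``bounded'' means bounded independently of $V$ and $T$. Let $\Sigma$ be the set of points of $V^\circ(K)$ of height at most $T$ that are not $d$-generic on $V$. It suffices to cover $\Sigma$.

\medskip
\emph{Step 1: lifting to covers.}
Let $x\in\Sigma$, and let $\rho:\pi_1^{\text{\'et}}(V^\circ,x)\to\GL(\cL_x)$ be the representation of the arithmetic fundamental group of the $K$-variety $V^\circ$. Let $G$ be its image. The point $x$ splits the projection to $\mathrm{Gal}(\bar K/K)$, so $G=M_V\Pi_x$ with $M_V$ normal. Therefore
$$[G:\Pi_x]=[M_V:M_V\cap\Pi_x]>d.$$
Choose $U\supset\Pi_x$ as in Lemma \ref{group}(ii). The set $G/U$ defines a finite \'etale cover $Y\to V^\circ$ over $K$, of degree greater than $d$. It is geometrically irreducible, because $M_V$ is transitive on $G/U$. It has a $K$-point above $x$, because $\Pi_x\subset U$.

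By Lemma \ref{group}(i), these covers fall into boundedly many $K$-isomorphism classes as $x$ varies. So it suffices to treat one cover $Y$. We fix a point $x_0\in\Sigma$ which gives rise to it, and take $\rho$, $G$, $M_V$ and $U$ at the base point $x_0$.

\medskip
\emph{Step 2: embedding $Y$ in a fixed variety.}
The subgroup $U_0=U\cap M_V$ is open in $M_V$, of index at most $d\ell^{r^2}$. By Lemma \ref{classes}(i), there are finitely many possibilities for $M_V$ up to conjugacy in $\GL_r(\Z_\ell)$. Each has finitely many open subgroups of such index. Hence there is an integer $\nu$, independent of $V$, $Y$ and $T$, such that
\begin{equation}\label{level}
M_V(\nu)\subset U_0 .
\end{equation}

Let $J\to X\times X$ be the finite \'etale cover over $K$ whose geometric fibre at $(x',x)$ is the set of all subsets of
$$\mathrm{Isom}(\cL_{x'}/\ell^\nu,\ \cL_x/\ell^\nu).$$
It is independent of $V$, $Y$ and $T$. We claim that $Y$ is isomorphic over $V^\circ$ to a connected component of the restriction of $J$ to $\{x_0\}\times V^\circ$.

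Write an element of $\pi_1^{\text{\'et}}(V^\circ,x_0)$ as $\gamma s$, where $\gamma$ is geometric and $s$ lies in the image of the section given by $x_0$. It acts on $\mathrm{Isom}(\cL_{x_0}/\ell^\nu,\cL_{x_0}/\ell^\nu)$ by
$$\varphi\longmapsto\rho(\gamma)\rho(s)\,\varphi\,\rho(s)^{-1}.$$
Let $\bar U_0$ be the reduction of $U_0$ modulo $\ell^\nu$. It is a point of the fibre of $J$ at $(x_0,x_0)$. Since $\rho(s)\in\Pi_{x_0}\subset U$, the element $\rho(s)$ normalizes $U_0$. So $\gamma s$ sends $\bar U_0$ to the coset $\rho(\gamma)\bar U_0$. By \eqref{level}, this coset equals $\bar U_0$ if and only if $\rho(\gamma)\in U_0$, that is, if and only if $\rho(\gamma s)\in U$. Thus the orbit of $\bar U_0$ is $G/U$, which proves the claim.

\medskip
\emph{Step 3: the determinant method.}
The scheme $J$ is quasi-projective. Fix an immersion $\iota:J\to\PP^M_K$. By (c) there is a constant $C\geq1$ such that
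$$H(\iota(y))\leq C\big(H(x')H(x)\big)^C$$
for each point $y$ of $J$ above $(x',x)$. Fix an integer $k\geq2C$.

Embed $Y$ in $\PP^N\times\PP^M$ by the covering map and $\iota$, and let $\bar Y$ be its closure. It is a component of the intersection of the closure of $J$ in $\PP^N\times\PP^N\times\PP^M$ with $\{x_0\}\times\bar V\times\PP^M$. Now embed $\PP^N\times\PP^M$ in a projective space by the monomials of bidegree $(k,1)$. The degree $\Delta$ of $\bar Y$ in this embedding is bounded, by B\'ezout's theorem. The two hyperplane classes $h_1,h_2$ are nef, so
$$\Delta=(kh_1+h_2)^m\cdot\bar Y\ \geq\ k^m\,h_1^m\cdot\bar Y=k^m\deg(Y/V^\circ)\deg V\ >\ k^md.$$

Let $y\in Y(K)$ lie above a point of height at most $T$. Since also $H(x_0)\leq T$, the height of $y$ in the new embedding is at most $CT^{k+2C}\leq CT^{2k}$. By Theorem \ref{broberg} and \eqref{choice}, all such $y$ lie on
$$O\big(T^{2k[K:\Q](m+2)/(kd^{1/m})}\big)=O(T^\eta)$$
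hypersurface sections of $\bar Y$ of bounded degree, and the implied constant is bounded. The projections of these sections to $V$ have bounded degree and dimension less than $m$.
\end{proof}

\begin{lemma}\label{rational}
For every $D$ and $\eps>0$ there is a constant $c$ with the following property. Let $Z\subset X$ be a closed $K$-subset of degree at most $D$, and let $T\geq1$. Then there are at most $cT^\eps$ subvarieties of $Z$, defined over $K$ and of degree at most $c$, such that each point of $Z(K)$ of height at most $T$ is $c$-generic on one of them.
\end{lemma}

\begin{proof}
We use induction on $\dim Z$, for all $D$ and $\eps$ at once. By (a) we may assume that $Z=V$ is a subvariety defined over $K$. If $V$ is a point there is nothing to prove.

Otherwise apply Lemma \ref{key} with $\eta=\eps/2$, and let $c_1$ be the resulting constant. The points that are $c_1$-generic on $V$ are accounted for by $V$ itself. The others lie on the singular locus of $V$ or on one of the $c_1T^{\eps/2}$ subsets given by the lemma. All these sets have smaller dimension and bounded degree. Apply the induction hypothesis with $\eps/2$ to each of them.
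\end{proof}

\begin{proof}[Proof of Theorem \ref{adic}]
It suffices to treat points of degree exactly $\delta$ over $K$. We prove the assertion for those that lie in a closed $K$-subset $Z\subset X$, with a constant that depends on $Z$ only through a bound for its degree. We use induction on $\dim Z$. The case $\dim Z=0$ is clear.

Let $S$ be the variety of unordered sets of $\delta$ distinct points of $X$, embedded in a projective space by Chow coordinates. It is smooth and geometrically irreducible. Let $S'=\{(\xi,x):x\in\xi\}$, with projections $p:S'\to S$ and $q:S'\to X$. The map $p$ is finite \'etale of degree $\delta$. Hence $\cL'=p_*q^*\cL$ is lisse on $S$, with stalks
$$\cL'_\xi=\bigoplus_{x\in\xi}\cL_x .$$
The sets $\xi$ contained in $Z$ form a closed subset $S_Z\subset S$ of bounded degree.

Let $x\in Z$ have degree $\delta$ and height at most $T$. Its conjugates form a point $\xi\in S_Z(K)$ of height $O(T^\delta)$. Apply Lemma \ref{rational} to $S$, $\cL'$ and $S_Z$, with exponent $\eps/(2\delta)$. We get a constant $c_1$ and $O(T^{\eps/2})$ subvarieties $W\subset S_Z$, defined over $K$ and of bounded degree, such that each $\xi$ as above is $c_1$-generic on one of them.

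For this $W$, let $W'$ be the geometric component of $p^{-1}(W^\circ)$ through $(\xi,x)$, and let $V\subset Z$ be the closure of $q(W')$. Each $W$ gives at most $\delta$ subvarieties $V$. They have bounded degree and are permuted by $\mathrm{Gal}(\bar K/K)$.

Let $G_1\subset M_W$ be the image of the geometric fundamental group of $W'$. It preserves the summand $\cL_x$. Let $G_2$ be its image in $\GL(\cL_x)$. The subgroup $G_1\cap\Pi_\xi$ has index at most $c_1$ in $G_1$. Its elements come from Galois automorphisms which preserve the summand $\cL_x$, and which therefore fix $x$. Hence
$$[G_2:G_2\cap\Pi_x]\leq c_1 .$$

Suppose that $x\in V^\circ$. The dense open subset $W''=W'\cap q^{-1}(V^\circ)$ of the smooth variety $W'$ still has monodromy group $G_2$ on $\cL_x$. The fibres of $W''\to V^\circ$ have boundedly many components. By (b), $G_2$ is a subgroup of bounded index in $M_V$. So $x$ is $c$-generic on $V$ for a bounded $c$.

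The remaining points lie on the singular loci of the subvarieties $V$. For each $W$ these loci together form a closed $K$-subset of bounded degree and of dimension less than $\dim Z$. Apply the induction hypothesis with $\eps/2$ to each of these $O(T^{\eps/2})$ sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{open}]
Let $c_1$ be the constant of Theorem \ref{adic}, and apply Lemma \ref{classes} with $D=c_1$. The members of the classes that are not dense lie in a proper closed subset of $X_\C$. The algebraic points of this subset lie in a proper closed $K$-subset $Z$.

Let $x\in X(\delta,T)\setminus Z$, and let $V$ be the subvariety given for $x$ by Theorem \ref{adic}. The class of $V$ is dense. We have $V=\{x\}$ for at most $c_1T^\eps$ points $x$.

Suppose that $\dim V>0$. By the hypothesis and Lemma \ref{classes}, the group $M_V$ is infinite and is normalized by an open subgroup of $M_X$. So its Lie algebra is a nonzero ideal in that of $M_X$, and $M_V$ is open in $M_X$. The index $[M_X:M_V]$ depends only on the class of $V$, hence it is bounded. Finally, $[M_X:M_X\cap\Pi_x]\leq c_1[M_X:M_V]$.
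\end{proof}

\section{Specialization of sections of abelian schemes}\label{s3}

In this section we prove Theorems \ref{cover} and \ref{main}. Choose a surjection $\Z^s\to\Gamma$, $a\mapsto P_a$. Let $\cL$ be the $\ell$-adic Tate module of the $1$-motive $[\Z^s\to A]$ (see \cite[Section 10.1]{De}). It is a lisse sheaf on $X$, and there is an exact sequence
$$0\longrightarrow T_\ell A\longrightarrow\cL\longrightarrow\Z_\ell^s\longrightarrow0 .$$
At a geometric point $x$, the elements of $\cL_x$ above $a\in\Z^s$ are the sequences
\begin{equation}\label{seq}
(Q_0,Q_1,Q_2,\dots)\quad\text{in }A_x,\qquad Q_0=P_a(x),\quad\ell Q_{i+1}=Q_i ,
\end{equation}
with the natural action of the fundamental group.

\begin{lemma}\label{orbit}
The section $P_a$ is constant on a subvariety $V$ if and only if, for some $m\geq1$, some element of $\cL$ above $ma$ has a finite orbit under $M_V$. In particular, if $P_a$ is constant on one member of a class from Lemma \ref{classes}, then it is constant on all members.
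\end{lemma}

\begin{proof}
We take the geometric generic point of $V$ as base point. Since $V^\circ$ is normal, the absolute Galois group of $\C(V)$ maps onto $M_V$.

Assume that \eqref{const} holds for $P=P_a$. Choose $b_i\in B(\C)$ with $b_0=b$ and $\ell b_{i+1}=b_i$. The sequence $(\tau(b_i))$ lies above $ma$ and is defined over $L$. So its orbit is finite.

Conversely, a sequence above $ma$ with a finite orbit is defined over a finite extension $L$ of $\C(V)$. Then $mP_a$ is divisible in $A(L)$ by all powers of $\ell$. Let $\tau:B_L\to A_L$ be the $L/\C$-trace. By the Lang--N\'eron theorem \cite{Co}, the group $A(L)/\tau(B(\C))$ is finitely generated. So the class of $P_a$ in this group is torsion, which gives \eqref{const}.

The last assertion follows from Lemma \ref{classes}(i), because $\pi_1(X(\C))$ acts trivially on the quotient $\Z_\ell^s$.
\end{proof}

\begin{lemma}\label{vanish}
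If $P\in\Gamma$ is constant on $V$ and vanishes at a point of $V^\circ$, then it vanishes on $V$.
\end{lemma}

\begin{proof}
Let $g$ be the relative dimension of $A$. Locally on $V^\circ(\C)$, a flat basis of the period lattice identifies the fibres of $A$ with $(\mathbb R/\Z)^{2g}$, and $P$ with a continuous map to this torus.

The relation \eqref{const} extends over a finite \'etale cover of a dense Zariski open subset of $V^\circ$. In these coordinates $\tau$ is given by a locally constant integer matrix. So the coordinates of $mP$, and hence those of $P$, are locally constant on a dense Zariski open subset of $V^\circ$. The complement of this subset does not disconnect $V^\circ$ locally. By continuity the coordinates are locally constant on all of $V^\circ$.

The zero set of $P$ is therefore open and closed in the connected space $V^\circ(\C)$. Since it is nonempty, $P$ vanishes on $V^\circ$, and so on $V$.
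\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
Take the subvarieties given by Theorem \ref{adic} for $\cL$. Let $x$ be $c$-generic on $V$, and suppose that $P_a(x)=0$. Then the zero sequence in \eqref{seq} is an element of $\cL_x$ above $a$, and it is fixed by $\Pi_x$. So its orbit under $M_V$ has at most $c$ elements. By Lemma \ref{orbit}, $P_a$ is constant on $V$. By Lemma \ref{vanish}, it vanishes on $V$. The reverse inclusion is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $c$ be the constant of Theorem \ref{cover}, and apply Lemma \ref{classes} with $D=c$. As in the proof of Theorem \ref{open}, choose a proper closed $K$-subset $Z$ that contains all algebraic points of the members of the classes that are not dense.

Let $x\in X(\delta,T)\setminus Z$ be exceptional, and let $V$ be the subvariety given for $x$ by Theorem \ref{cover}. Its class is dense. Take $P\neq0$ in $\ker\sigma_x$. By Lemma \ref{vanish} applied to $X$, the section $P$ is not constant on $X$. On the other hand $P$ vanishes on $V$. By Lemma \ref{orbit}, it is constant on all members of the class of $V$.

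These members are thus degenerate, and by Lemma \ref{classes}(ii) they cover a nonempty Zariski open set. Condition (N) forces $\dim V=0$. So $V=\{x\}$, and there are at most $cT^\eps$ such points.
\end{proof}

\begin{remark}
Suppose that, instead of (N), we only know that the degenerate subvarieties of dimension greater than $f$ do not cover a nonempty open set. The same proof shows that the exceptional points in $X(\delta,T)\setminus Z$ lie on $O(T^\eps)$ subvarieties of bounded degree and dimension at most $f$. For $K=\Q$ and $\delta=1$, each of these has $O(T^{f+1})$ rational points of height at most $T$. We get the bound $O(T^{f+1+\eps})$.
\end{remark}

\begin{remark}\label{sharp}
Let $E$ be an elliptic curve over $K$ with a point $Q\in E(K)$ of infinite order.
\begin{itemize}
\item Let $X=E$ and $A=E\times X$. Let $\Gamma$ be generated by the identity map and the constant section $Q$. Condition (N) holds, and all multiples of $Q$ are exceptional. So the exceptional rational points in Theorem \ref{main} can be Zariski dense.
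\item Pull this example back to $X=E\times\PP^1$. Now (N) fails, and all points of the lines $\{mQ\}\times\PP^1$ are exceptional. A proper closed subset contains only finitely many of these lines. Outside it the number of exceptional points grows at least like a fixed positive power of $T$. So (N) cannot be omitted.
\end{itemize}
\end{remark}

\section{Application to a family of hyperelliptic curves}\label{s4}

In this section we apply Theorem \ref{main} to a family whose base has twice the dimension of its fibres. Call a point of $X(\C)$ \emph{$K$-generic} if it lies on no proper closed $K$-subset. Every nonempty Zariski open set contains such a point. So (N) holds if no degenerate subvariety of positive dimension passes through a $K$-generic point.

\begin{lemma}\label{simple}
Assume that the generic fibre of $A$ is geometrically simple, and fix a polarization. Then the moduli map is constant on every degenerate subvariety $V$ through a $K$-generic point. In particular, {\rm (N)} holds if the moduli map is generically finite.
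\end{lemma}

\begin{proof}
Let $P$ be constant on $V$ but not on $X$, and write \eqref{const}. Then $P$ is not a torsion section. The generic point of $V$ maps to the generic point of $X$. So $A_L$ is simple and $P$ has infinite order in $A(L)$. Therefore $\tau$ is nonzero, hence surjective.

The fibres of $A$ over a dense open subset of $V$ are thus quotients of $B$. These form countably many isomorphism classes of polarized abelian varieties, so the moduli map is constant on $V$. Finally, a generically finite $K$-morphism has a finite fibre through each $K$-generic point.
\end{proof}

\begin{example}
Let $g\geq1$. For $t=(t_1,\dots,t_{2g})$, let $F_t$ be the unique polynomial
$$F_t(z)=z^{2g+1}+a_{2g-1}z^{2g-1}+\dots+a_1z+a_0$$
with $F_t(i)=t_i^2$ for $i=1,\dots,2g$. Let $X\subset\mathbb A^{2g}_\Q$ be the open set where $F_t$ is square-free. Let $A_t$ be the Jacobian of $y^2=F_t(z)$, and let $\Gamma$ be generated by the divisor classes
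$$P_i=(i,t_i)-\infty,\qquad i=1,\dots,2g.$$
We claim that the $P_i$ are independent and that (N) holds.

The family dominates the moduli space of hyperelliptic curves (of elliptic curves, if $g=1$). So its generic fibre is geometrically simple \cite{Mo}. Fix a $\Q$-generic point $t^0\in X(\C)$, and write $F=F_{t^0}=\prod_j(z-\alpha_j)$. The only relation between the $\alpha_j$ over $\Q$ is $\sum_j\alpha_j=0$. So they are nonzero, and the numbers $i/\alpha_j$ are pairwise distinct. The equations
$$w^2=u,\qquad t_i^2=\prod_j(i-u\alpha_j),\quad i=1,\dots,2g,$$
therefore define an irreducible curve $C$, which is a Galois cover of the $u$-line with group $(\Z/2\Z)^{2g+1}$. Let $V_0\subset X_\C$ be the image of the part $u\neq0$. It consists of all $t$ such that $F_t$ arises from $F$ by scaling the roots.

Let $V$ be a degenerate subvariety of positive dimension through $t^0$. By Lemma \ref{simple} and Torelli's theorem, the curves $y^2=F_t(z)$ with $t\in V$ are isomorphic. A curve determines $F_t$ up to scaling the roots and choosing the branch point at infinity. The scaling orbits are closed among square-free polynomials, and $V$ is irreducible. Hence $V=V_0$.

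Over $C$ the family becomes the constant Jacobian $A_{t^0}$, and $P_i$ becomes the nonconstant map
$$\phi_i=\big(i/u,\ t_i/w^{2g+1}\big)-\infty .$$
Suppose that $\sum m_iP_i$ is constant on $V_0$. Homomorphisms between constant abelian varieties are defined over $\C$, so $\sum m_i\phi_i$ is a constant map. The automorphism $t_i\mapsto-t_i$ of $C$ changes the sign of $\phi_i$ and fixes the other $\phi_j$. Hence $2m_i\phi_i$ is constant, and $m_i=0$ for each $i$. So $V_0$ is not degenerate and the $P_i$ are independent. This proves the claim.

By Theorem \ref{main}, for every $\eps>0$ there is a nonzero polynomial $R_\eps\in\Q[t_1,\dots,t_{2g}]$ such that
$$\#\{t\in X(\Q):\ H(t)\leq T,\ R_\eps(t)\neq0,\ \operatorname{rank}A_t(\Q)<2g\}=O(T^\eps).$$
For comparison, Masser's theorem gives $O(T^{2g}(\log T)^\kappa)$. The closed subset in Theorem \ref{main} is really needed here, since all points of $X$ on the hyperplanes $t_i=0$ are exceptional.
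\end{example}

\end{document}
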